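\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fS}{\mathfrak S}
\newcommand{\eps}{\varepsilon}
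\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\qp}{qp}
\DeclareMathOperator{\vol}{vol}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}}

\begin{document}

\title{Asymptotics for constellations in the Gaussian primes and for systems of norm forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Bateman--Horn asymptotic for any number of linear and binary quadratic norm forms composed with affine maps, assuming only that these maps have distinct kernels. In particular, we count asymptotically the homothetic copies of an arbitrary finite set in the Gaussian primes. The main inputs are the quasipolynomial inverse theorem of Leng, Sah, and Sawhney and the induction on step which underlies it.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
We start by fixing the class of polynomial systems under consideration. The norm of a fractional ideal $\fa$ is denoted $\Nm\fa$.

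\begin{definition}\label{def:system}
A \emph{norm system} in $d$ variables consists of number fields $K_1,\ldots,K_k$ of degrees $n_1,\ldots,n_k$, nonzero fractional ideals $\fa_j\subseteq K_j$, and affine maps $\psi_j\colon\Z^d\to\fa_j$ whose linear parts $\dot\psi_j\colon\Q^d\to K_j$ are surjective. Its polynomials are
\[P_j(x)=N_{K_j/\Q}(\psi_j(x))/\Nm\fa_j\in\Z[x_1,\ldots,x_d].\]
The system is \emph{transverse} if
\[\dim_\Q\dot\psi_i(\ker\dot\psi_j)\ge\max(1,n_i-1)\quad\text{whenever }i<j.\]
\end{definition}
\begin{remark*}
Suppose that every $n_j\le2$, and list the quadratic fields first. Then transversality says precisely that the kernels of the $\dot\psi_j$ are distinct.
\end{remark*}

Our main theorem verifies the conjecture of Bateman and Horn \cite{BH62}, in its many-variable form, for every transverse system.

\begin{theorem}\label{thm:main}
Consider a transverse norm system and a bounded Jordan measurable set $\Omega\subseteq\R^d$. As $N\to\infty$,
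\[\sum_{x\in N\Omega\cap\Z^d}\prod_{j=1}^k\Lambda(|P_j(x)|)=\Big(\vol(\Omega)\prod_p\fS_p+o(1)\Big)N^d,\]
where
\[\fS_p=(1-1/p)^{-k}\,\mathbb P_{x\in(\Z/p\Z)^d}\big[p\nmid P_1(x)\cdots P_k(x)\big].\]
\end{theorem}
\begin{remark*}
The product is taken in increasing order of $p$. It converges, and it is positive unless some $\fS_p$ vanishes. In degree at most two, the only systems left out are those in which two forms share a kernel, such as $(x,x+2)$ and $(x^2+y^2,x^2+2y^2)$.
\end{remark*}

The maps $(z,r)\mapsto z+rv_j$ from $\Z[i]\times\Z$ to $\Z[i]$ have distinct kernels when the $v_j$ are distinct. There is no local obstruction, as the point $(z,r)=(1,0)$ shows. Removing the logarithmic weights gives the following.

\begin{corollary}\label{cor:gauss}
Let $v_1,\ldots,v_k\in\Z[i]$ be distinct. The number of $(z,r)\in\Z[i]\times\Z$ with $|z|\le N$ and $1\le r\le N$ such that $z+rv_1,\ldots,z+rv_k$ are all Gaussian primes is
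\[\Big(\pi\prod_p\fS_p+o(1)\Big)\frac{N^3}{(2\log N)^k}.\]
Here $\fS_p$ is formed from the polynomials $|z+rv_j|^2$, and $\prod_p\fS_p>0$.
\end{corollary}

The same deduction works in every quadratic field, real or imaginary. The next consequence mixes quadratic and linear forms. Here the point $(1,\ldots,1)$ rules out local obstructions.

\begin{corollary}\label{cor:clique}
For every $d\ge2$ there are $\gg_d N^d/(\log N)^{d(d+1)/2}$ tuples of primes $p_1<\cdots<p_d\le N$, for large $N$, such that $p_i^2-p_ip_j+p_j^2$ is prime for all $i<j$.
\end{corollary}

\subsection{History and previous results}
When every $K_j$ is $\Q$, Theorem~\ref{thm:main} is the theorem of Green, Tao, and Ziegler on linear equations in primes \cite{GT10,GT12b,GTZ12}. Tao \cite{Tao06} proved that the Gaussian primes contain homothetic copies of every finite set, and Kai, Mimura, Munemasa, Seki, and Yoshino \cite{KMMSY} extended this to all number fields. These two works rest on hypergraph removal and do not give an asymptotic.

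Kai \cite{Kai23} obtained asymptotics for affine maps into a ring of integers under the assumption that each $\dot\psi_i$ is still surjective on the kernel of each other $\dot\psi_j$. This is the range in which the count is controlled by the usual Gowers norms. It includes the patterns $z+rv_j$ with $r\in\Z[i]$, but not those with $r\in\Z$.

A second line of work concerns a single quadratic form. Fouvry and Iwaniec \cite{FI97} counted primes $x^2+y^2$ with $x$ prime. Green and Sawhney \cite{GS24} counted primes $x^2+ny^2$ with both $x$ and $y$ prime. They combined Type I and Type II sums with concatenation theorems and with Leng's estimate \cite{Len23} for the Gowers norms of the von Mangoldt function. That estimate depends on the quasipolynomial inverse theorem of Leng, Sah, and Sawhney \cite{LSS24}. Green and Sawhney also announce there an asymptotic for the corners $z,z+r,z+ir$ in the Gaussian primes. Very recently Achenjang and Woo \cite{AW26} treated linear forms together with one quadratic form. The paper \cite{GS24} is the closest predecessor of ours, and we take from it the idea of treating bilinear sums in a number field by concatenation.

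To our knowledge, no asymptotic was known for general constellations. The difficulty is that several quadratic forms lead to box norms in several, possibly repeated, directions. For corners there are two distinct directions, and the obstructions to uniformity are the products $f(x)g(y)$. For general directions we have no such description. We show that none is needed, because multiplication in the number field rotates the directions.

\subsection{Organization of the paper I}
Section~\ref{sec:conv} sets up conventions, including the norms and the classes of sums that we use. With these available, Section~\ref{sec:outline} outlines the proof and describes the remaining sections.

\section{Conventions on number fields}\label{sec:conv}
\subsection{Sizes}
The parameter $N$ tends to infinity and $\cL=\log N$. Fields, lattices, subspaces, orders of norms, and a number $\eps\in(0,1/10)$ are fixed. Implied constants may depend on them unless we say otherwise.

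We write $\qp(R)$ for a quantity at most $\exp((\log R)^{O(1)})$. A number $R$ is \emph{moderate} if $\cL\le R\le\qp(\cL)$. Thus a bounded number of applications of $\qp$ keeps us among the moderate numbers. A quantity is \emph{negligible} if it is $O_C(\exp(-(\log\cL)^C))$ for every $C$. A \emph{scale} is a number $X\in[N^{1/3},N]$.

\subsection{Ideals, boxes, and cells}
Let $K$ have degree $n$ and ring of integers $\cO$, and let $\fa$ be a nonzero fractional ideal. We identify $\fa$ with $\Z^n$ and $K\otimes\R$ with $\R^n$ through a fixed basis, and write $|z|$ for the sup norm. A \emph{box at scale $X$} is a product of intervals on which $|\sigma z|\asymp X$ for every embedding $\sigma$ of $K$. A \emph{cell} of modulus $q$ is the intersection of such a box with a coset of $q\fa$ in $\fa$. Cells are products of arithmetic progressions, and an intersection of two cells is a cell.

For a function $\alpha$ on integral ideals we put $\alpha_\fa(z)=\alpha(z\fa^{-1})$. A given ideal equals $z\fa^{-1}$ for only $O(1)$ points $z$ of a box. We write $*$ for Dirichlet convolution, $\delta_1$ for its identity, and $\tau$ for the divisor function. We call $\alpha$ \emph{divisor-bounded} if $|\alpha|\le(\tau\cL)^{O(1)}$.

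By finiteness of the class group and the unit theorem, there is a finite set of integral ideals $\ft$ with the following property. To each integral ideal $\fb$ one can attach one such $\ft$ and an element $b\in\cO$ with $(b)=\fb\ft$ and $|\sigma b|\asymp(\Nm\fb)^{1/n}$ for all $\sigma$. Writing $\fa'=\fa\ft^{-1}$, we have $\fa\fb=b\fa'$, and so
\begin{equation}\label{eq:conv}
\sum_{z\in\fa}(\beta*\alpha)_\fa(z)F(z)=\sum_\fb\beta(\fb)\sum_{a\in\fa'}\alpha_{\fa'}(a)F(ab).
\end{equation}
In particular $\fa\fb$ has a basis of vectors of length $O((\Nm\fb)^{1/n})$, and it has $O(X^n/\Nm\fb)$ points in a box at scale $X$.

For moderate $Q$, let $\mu_Q$ be the M\"obius function restricted to ideals whose prime factors lie over primes $p\le Q$. Then $\rho_Q=\mu_Q*1$ is the indicator of the ideals whose norm has no prime factor $p\le Q$. Rankin's trick gives
\begin{equation}\label{eq:rankin}
\sum_{\Nm\fd>Z}\frac{|\mu_Q(\fd)|}{\Nm\fd}\ll Z^{-1/\log Q}\cL^{O(1)},
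\end{equation}
which is negligible if $Z$ is a fixed positive power of $N$.

\subsection{Box norms}
For $f$ supported on a box at scale $X$, put $\|f\|_p^p=X^{-n}\sum_z|f(z)|^p$. We call $f$ \emph{tame} if $\|f\|_p\le\cL^{O_p(1)}$ for each fixed $p$. Divisor-bounded functions are tame. A tame function is \emph{negligible} if its $L^1$ norm is negligible. By interpolation, each $\|f\|_p$ is then negligible.

Let $V_1,\ldots,V_s$ be rational subspaces of $K$. For real $f$ we define
\[\|f\|_{V_1,\ldots,V_s}^{2^s}=X^{-n-\sum\dim V_j}\sum_{z\in\fa}\ \sum_{h_j\in V_j\cap\fa}\ \prod_{\omega\in\{0,1\}^s}f(z+\omega\cdot h).\]
When every $V_j$ is $K$, this is the Gowers norm $\|f\|_{U^s}$; for complex $f$ one inserts the usual conjugates. When $s=0$ we interpret it as $X^{-n}|\sum_zf(z)|$. These seminorms satisfy the Gowers--Cauchy--Schwarz inequality, and H\"older's inequality shows that they are $O(\|f\|_{2^s})$. If $M\asymp X$ is a large enough prime, they agree up to a constant factor with the corresponding norms on $\fa/M\fa$. We also have $\|f\|_{U^s}\ll\|f\|_{U^{s+1}}$.

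We use Cauchy--Schwarz in the following form. Let $k_1,\ldots,k_s$ be independent random variables, let $F$ be real, and let $g_j$ be $1$-bounded and independent of $k_j$. Then
\begin{equation}\label{eq:boxCS}
\Big|\E_kF(k)\prod_jg_j(k)\Big|^{2^s}\le\E_{k^0,k^1}\prod_{\omega\in\{0,1\}^s}F(k_1^{\omega_1},\ldots,k_s^{\omega_s}).
\end{equation}

\subsection{Type I and Type II sums}
\begin{definition}\label{def:types}
Fix a box at scale $X$. A \emph{Type I sum} of level $Y$ and modulus $q$ is a real function
\[T(z)=\sum_{\fb\mid z\fa^{-1},\ \Nm\fb\le Y}w_\fb(z)\]
on the box, where $|w_\fb(z)|\le(\tau(\fb)\cL)^{O(1)}$ and
\[|w_\fb(z)-w_\fb(z')|\le(\tau(\fb)\cL)^{O(1)}|z-z'|/X\quad\text{whenever }z\equiv z'\bmod q\fa.\]
A \emph{Type II sum} is a function $(\beta*\alpha)_\fa$ with $\alpha,\beta$ real and divisor-bounded and $\beta$ supported on $X^{n/3}\le\Nm\fb\ll X^{2n/3}$.
\end{definition}

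Consider a cell of diameter $X/R$ whose modulus is divisible by $q$. On it, a Type I sum equals $(\beta*1)_\fa+O((\tau\cL)^{O(1)}/R)$ for a divisor-bounded $\beta$. We refer to this as \emph{freezing the weights}.

Finally, we record a special case of \cite[Lemma~4.5]{GT12}.
\begin{lemma}\label{lem:vino}
Fix $j\ge1$. There is $C$ such that the following holds for $0<\delta\le1/2$, $B\ge\delta^{-C}$, and $\eta\le\delta^C$. Let $P(u)=cu^j+\cdots$ be a real polynomial with $\|P(u)\|_{\R/\Z}\le\eta$ for at least $\delta B$ integers $u$ in an interval of length $B$. Then $\|mc\|_{\R/\Z}\le\eta\delta^{-C}B^{-j}$ for some $1\le m\le\delta^{-C}$.
\end{lemma}

\section{Proof outline}\label{sec:outline}
We describe the argument for $K=\Q(i)$. By Cauchy--Schwarz, one must show that the von Mangoldt function of $K$ is close to a model in a norm $\|\cdot\|_{V_1,\ldots,V_s}$, where the $V_j$ are arbitrary lines. Equivalently, the difference must be nearly orthogonal to the dual functions $D$ of this norm.

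\subsection{Rotating the directions}
Consider $\sum_{a,b}\alpha(a)\beta(b)D(ab)$ with $|b|\le N^{1/2-\eps}$. For fixed $b$, the sum over $a$ is controlled by a box norm of $\alpha$ along the lines $b^{-1}V_j$. These lines turn as $b$ varies, so concatenation bounds the whole sum by a Gowers norm of $\alpha$. We may therefore replace the coefficient of the long variable by anything that is close to it in a Gowers norm. After doing so we are left with Type I sums.

\subsection{Type I sums}
When $\alpha=1$ there appears to be nothing to gain. However, the constant $1$ is Gowers-close to $\gamma*1$, where $\gamma$ is a normalized indicator of the primes of some moderate size. So we may replace $\beta*1$ by $\gamma*\beta*1$. We now regard $\gamma$ as the short factor and $\beta*1$ as the long one, and replace the latter by a Type I sum of moderate level. The outcome is that $D$ correlates with a cell. This removes one direction from the box norm, and we iterate. The insertion of a small prime is reminiscent of the Daboussi--K\'atai criterion \cite{Kat86}, and the iteration is a form of Peluse's degree lowering \cite{Pel19}.

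\subsection{Quantitative bounds}
Each of these replacements requires Gowers uniformity on $\cO$, saving at least a large power of $\log N$. At this precision the inverse theorem of \cite{LSS24} produces nilmanifolds of dimension $(\log\log N)^{O(1)}$. An induction on dimension would lose a factor doubly exponential in this quantity, which exceeds $N$. As in \cite[Section~5]{LSS24}, we induct on the step instead. There are then only $O(1)$ stages, each with a quasipolynomial loss, and all moduli stay moderate.

The range $|b|=N^{1/2\pm\eps}$ is out of reach. As in \cite{DFI95,GS24}, we discard it using an upper bound sieve. This is why the error term in Theorem~\ref{thm:main} is only $o(N^d)$.

\subsection{Organization of the paper II}
Section~\ref{sec:equi} treats the Gowers norms of Type I and Type II sums. Section~\ref{sec:concat} contains the concatenation step and Section~\ref{sec:lower} the degree lowering step. In Section~\ref{sec:primes} we deduce directional uniformity of the primes, and in Section~\ref{sec:final} we prove Theorem~\ref{thm:main}. Appendix~\ref{app:concat} proves a concatenation lemma and Appendix~\ref{app:sieve} collects the sieve estimates.

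\section{Efficient equidistribution for Type I and Type II sums}\label{sec:equi}
Our conventions on nilmanifolds are those of \cite[Sections~2--3]{LSS24}. A nilsequence $F(g(z)\Gamma)$ of degree $O(1)$ has \emph{size} $R$ if $G/\Gamma$ has dimension at most $\log R$ and complexity at most $R$, and $\|F\|_{\mathrm{Lip}}\le R$. We write $G_{(s)}$ for the lower central series.

A real polynomial $P(z)=\sum_{\mathbf i}c_{\mathbf i}z^{\mathbf i}$ on $\Z^n$ of degree $O(1)$ is \emph{$R$-major at scale $X$} if there is $1\le m\le R$ with $\|mc_{\mathbf i}\|_{\R/\Z}\le RX^{-|\mathbf i|}$ for all $\mathbf i\ne0$. Up to replacing $R$ by $R^{O(1)}$, this is equivalent to $\|mP\|_{C^\infty[X]}\le R$ for some $m\le R$. With the same loss, the property survives integer translations of size at most $RX$, changes of $X$ by a factor of at most $R$, and invertible rational linear substitutions of height at most $R$.

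We quote the following results. Here $R\ge3$.

\begin{theorem}[{\cite[Theorem~1.2]{LSS24}}]\label{thm:inverse}
Fix $t\ge2$. If $f\colon[X]\to\mathbb C$ is $1$-bounded and $\|f\|_{U^t[X]}\ge1/R$, then $|\E_{x\in[X]}f(x)\phi(x)|\ge1/\qp(R)$ for a nilsequence $\phi$ of degree $t-1$ and size $\qp(R)$.
\end{theorem}

\begin{theorem}[Leng \cite{Len23}; see {\cite[Theorem~5.2]{LSS24}}]\label{thm:leng}
Let $F(g(z)\Gamma)$ be a nilsequence on $\Z^n$ of size $R$. Suppose that $G$ is at most $s$-step and that $F$ has a $G_{(s)}$-vertical frequency $\xi$ of height at most $R$. Suppose that $X$ exceeds a suitable $\qp(R)$ and that $|\E_{z\in[X]^n}F(g(z)\Gamma)|\ge1/R$. Then there are at most $\dim G$ horizontal characters $\eta_i$, of size $\qp(R)$, such that:
\begin{itemize}
\item each $\eta_i\circ g$ is $\qp(R)$-major at scale $X$;
\item $\xi([[w_1,w_2],\ldots,w_s])=0$ for all $w_1,\ldots,w_s\in\bigcap_i\ker\eta_i$.
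\end{itemize}
\end{theorem}

\begin{fact}[{\cite[Appendices A and B]{Len23}, \cite[Section~3]{LSS24}}]\label{fact:nil}
Let $F(g(z)\Gamma)$ have size $R$, with $G$ at most $s$-step.
\begin{enumerate}
\item Up to a uniform error $1/R$, the function $F$ is a sum of $\qp(R)$ functions with $G_{(s)}$-vertical frequencies, whose heights and Lipschitz norms are $\qp(R)$.
\item Let $\eta_i$ be horizontal characters of size at most $R$ such that each $\eta_i\circ g$ is $R$-major at scale $X$. Then $g=\epsilon g'\gamma$, where $\epsilon$ is $(\qp(R),X)$-smooth, $g'$ takes values in $\bigcap_i\ker\eta_i$, and $\gamma\Gamma$ is periodic with period $\qp(R)$.
\item The size remains $\qp(R)$ under the following operations: taking a bounded number of products; translating $F$ on the left by an element within distance $R$ of the identity; restricting to an $R$-rational subgroup; descending to the quotient by an $R$-rational central subgroup under which $F$ is invariant.
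\end{enumerate}
\end{fact}

We first extend the inverse theorem to tame functions. The device of substituting a dual function is the ``stashing'' of Manners \cite{Man21}, used in this way by Altman and Sawhney \cite{AS25}.

\begin{lemma}\label{lem:tame}
Let $R$ be moderate and let $f$ be tame on a box $\Omega$ at scale $X$, with $\|f\|_{U^t}\ge1/R$. Then there are a box $\Omega'\subseteq\Omega$ and a nilsequence $\phi$ on $\fa$ of size $\qp(R)$ such that $|\sum_{z\in\Omega'}f(z)\phi(z)|\ge X^n/\qp(R)$.
\end{lemma}
\begin{proof}
For a suitable integer $M\asymp X$, the map $z\mapsto\sum_iz_iM^{i-1}$ is a Freiman isomorphism from $\Omega\cap\fa$ into an interval of length $O(X^n)$. Nilsequences pull back to nilsequences under this map. Hence Theorem~\ref{thm:inverse} holds for bounded functions on $\Omega$.

Consider a Gowers inner product of functions $f_\omega$ on $\Omega$ with $\|f_\omega\|_{2^t}\le R_1$, and suppose that it is at least $1/R_1$ in absolute value. Write it as $X^{-n}\sum_zf_{\omega_0}(z)D(z)$, where $D$ is supported on $\Omega$ and formed from the other vertices. H\"older's inequality gives $\|D\|_\infty\le R_1^{O(1)}$, and Cauchy--Schwarz gives $\|D\|_2\ge R_1^{-O(1)}$. Now $\|D\|_2^2$ is the same inner product with $\overline D$ at $\omega_0$, so $\|D\|_{U^t}\ge R_1^{-O(1)}$. Thus $D$ correlates with a nilsequence $\phi_{\omega_0}$ of size $\qp(R_1)$. In other words, we may replace $f_{\omega_0}$ by $\one_\Omega\phi_{\omega_0}$ and keep the inner product at least $1/\qp(R_1)$.

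Starting from $f$ at every vertex, we do this in turn for each $\omega_0\neq0$, and then fix $h$ by the pigeonhole principle. This shows that $f$ correlates with $\prod_{\omega\ne0}(\one_\Omega\phi_\omega)(z+\omega\cdot h)$, which has the required form.
\end{proof}

\begin{lemma}\label{lem:poly}
Let $R$ be moderate, let $A\ge N^{1/10}$ and $B\ge1$, and let $P,P'$ be real polynomials of degree $O(1)$ on $K\otimes\R$. Assume that $P'=0$ or $B\ge N^{1/10}$. Suppose that $a\mapsto P(ab)+P'(a)$ is $R$-major at scale $A$ for at least $B^n/R$ nonzero $b\in\cO$ with $|b|\ll B$. Then $P$ is $R^{O(1)}$-major at scale $AB$.
\end{lemma}
\begin{proof}
If $B\le R^C$, then $P'=0$, and we undo the substitution $a\mapsto ab$ for a single $b$. Otherwise, the pigeonhole principle gives a line $\{b_0+u:u\in\Z\}$ containing $\gg B/R^2$ of the given $b$, all with the same multiplier $m$. Consider a monomial $a^{\mathbf i}$ of degree $j\ge1$. Its coefficient in $P(a(b_0+u))+P'(a)$ is a polynomial in $u$ of degree at most $j$. The coefficient of $u^j$ in this polynomial is the coefficient $c_{\mathbf i}$ of $a^{\mathbf i}$ in $P$. Lemma~\ref{lem:vino} gives $\|m_{\mathbf i}c_{\mathbf i}\|_{\R/\Z}\le R^{O(1)}(AB)^{-j}$ with $1\le m_{\mathbf i}\le R^{O(1)}$. We take the product of the $m_{\mathbf i}$.
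\end{proof}

The next proposition follows the scheme of Green and Tao \cite{GT12b}. That scheme was made efficient over $\Z$ by Leng \cite{Len23} and carried over to number fields by Kai \cite{Kai23}.

\begin{proposition}\label{prop:gowers}
Fix $t\ge2$ and let $R$ be moderate. Let $f$ be a function on a box at scale $X$. Suppose that $f$ is the sum of a Type I sum of level $O(X^{2n/3})$ and modulus at most $R$, a Type II sum, and a negligible function. If $\|f\|_{U^t}\ge1/R$, then there is a cell $\cC$ of modulus $\qp(R)$ with $|\sum_{z\in\cC}f(z)|\ge X^n/\qp(R)$.
\end{proposition}
\begin{proof}
Consider the following assertion, for $s\ge0$ and moderate $R_1\ge R$.
\begin{quote}
There are a cell $\cC$ of modulus $q\le R_1$ and a nilsequence $\phi=F(g(\cdot)\Gamma)$ of size $R_1$, with $G$ at most $s$-step, such that $|\sum_{\cC}f\phi|\ge X^n/R_1$.
\end{quote}
By Lemma~\ref{lem:tame} it holds with $s=O(1)$ and $R_1=\qp(R)$. For $s=0$ it is the desired conclusion. So it suffices to lower $s$ by one at the cost of replacing $R_1$ by $\qp(R_1)$. Below, $R_2,R_3,\ldots$ are all $\qp(R_1)$. By Fact~\ref{fact:nil}(1) we may assume that $F$ has a $G_{(s)}$-vertical frequency $\xi$.

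\step{Step 1: Passing to the long variable.}
Either the Type I sum or the Type II sum correlates with $\one_\cC\phi$. In the first case we freeze the weights on a subcell. We then apply \eqref{eq:conv} and restrict to one $\ft$ and one dyadic range $|b|\asymp B$. With $A=X/B$ and some cell $\cC_1$ of modulus $q_1\le R_2$, this gives
\[\Big|\sum_b\beta(b)\sum_{a\in\fa'}\alpha(a)(\one_{\cC_1}\phi)(ab)\Big|\ge X^n/R_2.\]
Here $A\gg X^{1/3}$. In the Type I case $\alpha=1$, and in the Type II case $B\gg X^{1/3}$.

In the Type I case, Cauchy--Schwarz in $b$ shows that $|\sum_a(\one_{\cC_1}\phi)(ab)|\ge A^n/R_3$ for at least $B^n/R_3$ values of $b$. In the Type II case, we apply Cauchy--Schwarz in $a$, which duplicates $b$, and then in the pair $(b,b')$ to remove $\beta$. Fixing $b'$, we find
\[\Big|\sum_a(\one_{\cC_1}\phi)(ab)\overline{(\one_{\cC_1}\phi)(ab')}\Big|\ge A^n/R_3\]
for at least $B^n/R_3$ values of $b$.

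In both cases $a$ runs over the points of a convex body which lie in certain classes modulo $q_1$. We cut this set into cubes $a_0+q_1[A']^n$ with $A'=\lfloor A/R_4\rfloor$ and discard those meeting the boundary. For each of these $b$, the average of $\phi(ab)$, respectively $\phi(ab)\overline{\phi(ab')}$, over one such cube is at least $1/R_4$ in absolute value.

\step{Step 2: Applying equidistribution.}
We apply Theorem~\ref{thm:leng} on each of these cubes. In the Type I case we use the group $G$. In the Type II case we use $G\times G$, with frequency $(\xi,-\xi)$. As the dimension is $(\log R_1)^{O(1)}$, there are only $\qp(R_1)$ possible lists of characters. So one list $(\eta_i,\eta_i')$ serves for at least $B^n/R_5$ values of $b$, where $\eta_i'=0$ in the Type I case. For these $b$, the polynomial
\[a\mapsto\eta_i(g(ab))+\eta_i'(g(ab'))\]
is $R_5$-major at scale $A$. By Lemma~\ref{lem:poly}, each $\eta_i\circ g$ is $R_6$-major at scale $X$.

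Let $H=\bigcap_i\ker\eta_i$, a normal subgroup of $G$. We apply the second conclusion of Theorem~\ref{thm:leng} to elements of $H$, respectively $H\times\{\mathrm{id}\}$. It shows that $\xi$ vanishes on $H_{(s)}$.

\step{Step 3: Lowering the step.}
Factor $g=\epsilon g'\gamma$ as in Fact~\ref{fact:nil}(2). Split $\cC$ into $\qp(R_1)$ cells so small that on each of them $\gamma\Gamma=\gamma_0\Gamma$ is constant and $\epsilon$ may be replaced by a constant $\epsilon_0$. Both constants may be taken within distance $\qp(R_1)$ of the identity. On one of these cells, $f$ correlates with
\[F\big(\epsilon_0\gamma_0\cdot(\gamma_0^{-1}g'(z)\gamma_0)\Gamma\big).\]
The sequence $\gamma_0^{-1}g'\gamma_0$ takes values in $H$, and $F(\epsilon_0\gamma_0\,\cdot)$ is invariant under $H_{(s)}$. By Fact~\ref{fact:nil}(3), this is a nilsequence of size $\qp(R_1)$ on $H/H_{(s)}$, a group of step at most $s-1$.
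\end{proof}

As a first application we lower the level of a Type I sum. For a divisor-bounded $\beta$ supported on $\Nm\fb\le N^n$, and for $Z\le N$, define
\[y_\beta(\fq)=\sum_{\fq\mid\fb}\frac{\beta(\fb)}{\Nm\fb},\qquad\beta^Z(\fb)=\Nm\fb\sum_{\Nm(\fb\fe)\le Z}\mu(\fe)y_\beta(\fb\fe).\]
Since $|y_\beta(\fq)|\le(\tau(\fq)\cL)^{O(1)}/\Nm\fq$, the function $\beta^Z$ is divisor-bounded uniformly in $Z$. It is supported on $\Nm\fb\le Z$. By M\"obius inversion, $y_{\beta^Z}(\fq)=y_\beta(\fq)$ whenever $\Nm\fq\le Z$.

\begin{corollary}\label{cor:trunc}
Let $\beta$ be real, divisor-bounded, and supported on $\Nm\fb\le X^{n/2}$. Let $w$ be a bounded real function with Lipschitz constant $O(1/X)$ on a box at scale $X$. Let $R$ and $Z$ be moderate, with $Z$ exceeding a suitable $\qp(R)$. Then $\|w\cdot((\beta-\beta^Z)*1)_\fa\|_{U^t}\le1/R$.
\end{corollary}
\begin{proof}
By Proposition~\ref{prop:gowers}, it suffices to show that the sum of this function over a cell of modulus $q\le Z^{1/n}$ is a negligible multiple of $X^n$. By freezing $w$ on smaller cells, we may take $w=1$.

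The density of $\{z:\fb\mid z\fa^{-1}\}$ in a given class modulo $q\fa$ has the form $h(\fb+q\cO)/\Nm\fb$, where $h$ is a function on the divisors of $q\cO$. Writing $h=1*h'$, the main term of the sum is proportional to
\[\sum_{\fq\mid q\cO}h'(\fq)\big(y_\beta(\fq)-y_{\beta^Z}(\fq)\big)=0.\]
The error in counting lattice points is $\ll\sum_\fb(\tau(\fb)\cL)^{O(1)}(X/(\Nm\fb)^{1/n})^{n-1}\ll X^{n-1/2}\cL^{O(1)}$.
\end{proof}

\section{Concatenation step}\label{sec:concat}
For probability measures $\mu_1,\ldots,\mu_s$ on a finite abelian group $G$ and a real function $f$ on $G$, put
\[[f]_{\mu_1,\ldots,\mu_s}=\E_{x\in G}\E_{h_j^0,h_j^1\sim\mu_j}\prod_{\omega\in\{0,1\}^s}f(x+h_1^{\omega_1}+\cdots+h_s^{\omega_s}).\]
Concatenation theorems originate with Tao and Ziegler \cite{TZ16}. Polynomial bounds are due to Peluse and Prendiville \cite{PP24}, Kuca \cite{Kuc23}, and Kravitz, Kuca, and Leng \cite{KKL24}. The following version is proved by their method in Appendix~\ref{app:concat}.

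\begin{lemma}\label{lem:concat}
Fix $s\ge1$, $C_0\ge1$, and a power of two $m\ge2$. There are $t$ and $C$ such that the following holds for $0<\delta\le1/2$. Let $i$ be a random index, let $i_1,\ldots,i_m$ be independent copies of it, and let $\mu_{1,i},\ldots,\mu_{s,i}$ be probability measures on $G$. Suppose that for each $j$ there is an event $\mathcal E_j$ of probability at least $1-\delta^C$ with
\begin{equation}\label{eq:flat}
\E\,\one_{\mathcal E_j}\sum_{\xi\in\widehat G}\prod_{u=1}^m|\widehat{\mu_{j,i_u}}(\xi)|^2\le C_0.
\end{equation}
If $f\colon G\to[-1,1]$ satisfies $\E_i[f]_{\mu_{1,i},\ldots,\mu_{s,i}}\ge\delta$, then $\|f\|_{U^t(G)}\ge\delta^C$.
\end{lemma}

For the rest of this section and the next, $n\ge2$ and $V_1,\ldots,V_s$ are rational hyperplanes of $K$, not necessarily distinct. We allow $s=0$. A \emph{dual function} is a function
\begin{equation}\label{eq:dual}
D(z)=\one_\cC(z)\,N^{-s(n-1)}\sum_{h_j\in V_j\cap\fa}\ \prod_{\omega\in\{0,1\}^s\setminus\{0\}}f_\omega(z+\omega\cdot h),
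\end{equation}
where $\cC$ is a cell of any modulus at scale $N$ and the $f_\omega$ are real and tame at scale $N$. By H\"older's inequality $\|D\|_p\ll\prod_\omega\|f_\omega\|_{2^sp}$, so $D$ is tame.

\begin{proposition}\label{prop:bilinear}
There are $t$ and $C$ such that the following holds for moderate $R$. Let $\alpha,\beta$ be real and divisor-bounded, with $\beta$ supported on $R^C\le\Nm\fb\le N^{n(1/2-\eps)}$. Suppose that $\|\alpha_{\fa'}\one_\Omega\|_{U^t}\le R^{-C}$ for every $\fa'=\fa\ft^{-1}$ and every box $\Omega$ at a scale $N/(\Nm\fb)^{1/n}$ with $\beta(\fb)\ne0$. Then every dual function $D$ satisfies
\[\Big|\sum_z(\beta*\alpha)_\fa(z)D(z)\Big|\le N^n/R.\]
\end{proposition}
\begin{proof}
Apply \eqref{eq:conv}. At the cost of a factor $O(\cL)$, we restrict to one $\ft$ and one dyadic range $|b|\asymp B$, and put $A=N/B$. The quotients $z/b$ with $z\in\cC$ lie in $O(1)$ disjoint boxes at scale $A$. We restrict $\alpha_{\fa'}$ to one of them and call the result $\alpha$. Put $S_b=A^{-n}\sum_a\alpha(a)D(ab)$. In the first three steps we assume that $\alpha$ and the $f_\omega$ are $1$-bounded and prove, for some $c>0$, that
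\begin{equation}\label{eq:Sb}
B^{-n}\sum_b|S_b|\ll(B^{-1}+\|\alpha\|_{U^t})^c.
\end{equation}

\step{Step 1: Rotating the hyperplanes.}
Let $V_{s+1},\ldots,V_{s+n}$ be the coordinate hyperplanes for $\fa$. Then $\one_\cC$ is a product of $n$ factors, each invariant under one of them. Write $V_j=\ker\ell_j$ with $\ell_j$ integer-valued on $\fa'$. In the coordinates of $\fa'$ we have $\ell_j(ab)=a\cdot L_j(b)$, where $L_j\colon\cO\to\Z^n$ is linear and injective.

Put $H=\lfloor A/B\rfloor$, so that $H\ge B^\eps$. Let $\mu_{j,b}$ be the law of
\[k_j=\sum_{u<v}h_{uv}\big(L_j(b)_ve_u-L_j(b)_ue_v\big)\in\fa',\]
where the $h_{uv}$ are independent and uniform on $\{1,\ldots,H\}$. Then $|k_j|\ll A$ and $k_jb\in V_j\cap\fa$.

In the sum defining $S_b$, substitute $a\mapsto a+\sum_{j\le s+n}k_j$ and $h_j\mapsto h_j-k_jb$ for $j\le s$, and average over the $k_j$. Only $|a|\ll A$ and $|h_j|\ll N$ contribute. The factor $f_\omega$ does not depend on $k_j$ if $\omega_j=1$. Each factor of $\one_\cC$ does not depend on one of $k_{s+1},\ldots,k_{s+n}$. So \eqref{eq:boxCS} and H\"older's inequality give
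\[|S_b|^{2^{s+n}}\ll[\alpha]_{\mu_{1,b},\ldots,\mu_{s+n,b}}.\]
We compute the right side in $G=\fa'/M\fa'$, where $M\asymp A$ is a prime large enough that no sum below wraps around. The right side is nonnegative, so we may let $b$ range uniformly over all elements of $\cO$ with $|b|\ll B$.

\step{Step 2: Counting large Fourier coefficients.}
Fix $j$ and drop it from the notation. For $\xi\in(M^{-1}\Z/\Z)^n$, put $\Phi(\xi)=\E_b|\widehat{\mu_b}(\xi)|^2$. Suppose that $\Phi(\xi)\ge\delta$, where $B^{-c_1}\le\delta\le1/2$ and $c_1>0$ is small. For a proportion at least $\delta/2$ of the $b$, we then have
\[\|\xi_uL(b)_v-\xi_vL(b)_u\|_{\R/\Z}\le\delta^{-1/2}/H\quad\text{for all }u\neq v.\]
Given $u$, choose $v\ne u$ and a fixed $b_*\in\cO$ such that $L(b_*)$ is a nonzero multiple of $e_v$. Some line in the direction $b_*$ contains $\gg\delta B$ of these $b$. Lemma~\ref{lem:vino} gives $\|m_u\xi_u\|_{\R/\Z}\le\delta^{-O(1)}/(HB)$ with $1\le m_u\le\delta^{-O(1)}$. As $HB\asymp M$, there are at most $\delta^{-O(1)}$ such $\xi$. Hence, for $m$ large,
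\begin{equation}\label{eq:large}
\sum_{\xi:\,\Phi(\xi)\ge B^{-c_1}}\Phi(\xi)^m\ll1.
\end{equation}

\step{Step 3: Applying concatenation.}
Let $\mathcal E$ be the event that $b_1$ and $b_2$ are linearly independent over $\Q$. It has probability $1-O(1/B)$. On $\mathcal E$, the vectors defining $\mu_{b_1}$ and $\mu_{b_2}$ span two distinct hyperplanes, so $n$ of them are linearly independent. It follows that $\|\mu_{b_1}*\mu_{b_2}\|_\infty\le H^{-n}$. By Parseval,
\[\sum_\xi|\widehat{\mu_{b_1}}(\xi)\widehat{\mu_{b_2}}(\xi)|^2\le(M/H)^n\ll B^n.\]
Thus the $\xi$ with $\Phi(\xi)<B^{-c_1}$ contribute $O(B^{n-c_1(m-2)})$ to \eqref{eq:flat}. Together with \eqref{eq:large}, this verifies \eqref{eq:flat} for a fixed large $m$. Lemma~\ref{lem:concat} now gives \eqref{eq:Sb}.

\step{Step 4: Removing boundedness.}
In general, truncate $\alpha$ and the $f_\omega$ at a height $J$. For each fixed $p$, truncating a function $f$ changes it pointwise by at most $|f|^{p+1}/J^p$. By H\"older's inequality, the sum to be bounded changes by at most $N^n\cL^{O(1)}/J$. The norm $\|\alpha\|_{U^t}$ changes by at most $\cL^{O_p(1)}J^{-p}$. By Cauchy--Schwarz in $b$ and \eqref{eq:Sb}, the sum is therefore at most
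\[N^n\cL^{O(1)}\Big(J^{-1}+J^{2^s}\big(B^{-1}+R^{-C}+\cL^{O_p(1)}J^{-p}\big)^{c/2}\Big).\]
We choose $p$ with $cp/2\ge2^s+1$, then take $J$ to be a large power of $R$, and finally take $C$ large.
\end{proof}

\section{Degree lowering step}\label{sec:lower}
We now prove the analogue of Proposition~\ref{prop:gowers} for Type I sums and box norms along hyperplanes.

\begin{proposition}\label{prop:typeI}
Let $R$ be moderate, and let $T$ be a Type I sum at scale $N$ of level $N^{n(1/2-\eps)}$ and modulus at most $R$. Suppose that $\|T\one_\cC\|_{V_1,\ldots,V_s}\ge1/R$ for a cell $\cC$ of modulus at most $R$. Then there is a cell $\cC'$ of modulus $\qp(R)$ with $|\sum_{z\in\cC'}T(z)|\ge N^n/\qp(R)$.
\end{proposition}
\begin{proof}
The case $s=0$ is trivial. By induction, it suffices to find a cell $\cC'$ of modulus $\qp(R)$ with $\|T\one_{\cC'}\|_{V_2,\ldots,V_s}\ge1/\qp(R)$.

\step{Step 1: Setup.}
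Let $D$ be the dual function \eqref{eq:dual} with cell $\cC$ and with every $f_\omega=T\one_\cC$. Then $\sum_zT(z)D(z)\ge N^nR^{-2^s}$. Freeze the weights on a subcell $\cC_1$ of modulus at most $R^2$, put $D_1=D\one_{\cC_1}$, and pass to a dyadic range. This gives a divisor-bounded $\beta$, supported on $\Nm\fb\asymp B^n$ with $\Nm\fb\le N^{n(1/2-\eps)}$, such that
\begin{equation}\label{eq:corr}
\Big|\sum_z(\beta*1)_\fa(z)D_1(z)\Big|\ge N^n/R_1,\qquad R_1=R^{O(1)}.
\end{equation}

\step{Step 2: Inserting a prime.}
We claim that, after replacing $R_1$ by $3R_1$, the bound \eqref{eq:corr} holds for some divisor-bounded function supported on ideals of norm $\qp(R)$. If $B\le R_1^{C'}$, for a large constant $C'$, there is nothing to prove. Otherwise let $Z=\qp(R_1)$ be large. Let $\mathcal P$ be the set of prime ideals with norm in $(Z,2Z]$, and put
\[\gamma(\fp)=\frac{\Nm\fp}{|\mathcal P|}\one_{\mathcal P}(\fp).\]
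By the prime ideal theorem $|\gamma|\ll\cL$. Also $y_\gamma(\cO)=1$, and $y_\gamma(\fq)=0$ for $1<\Nm\fq\le Z$. Hence $\gamma^Z=\delta_1$, and we have the identity
\begin{equation}\label{eq:identity}
\beta*1=\gamma*\beta^Z*1+\gamma*\big((\beta-\beta^Z)*1\big)-\beta*\big((\gamma-\gamma^Z)*1\big).
\end{equation}

In the second term on the right, the long factor lives at scale $N/Z^{1/n}$. In the third it lives at scale $N/B$. Corollary~\ref{cor:trunc} applies to both long factors. So, if $Z$ is large enough, their $U^t$ norms are at most $(3R_1)^{-C}$, with $t$ and $C$ as in Proposition~\ref{prop:bilinear}. The short factors $\gamma$ and $\beta$ are supported on ideals of norm at least $(3R_1)^C$. By that proposition, each of these two terms contributes at most $N^n/(3R_1)$ to \eqref{eq:corr}. This proves the claim, with the function $\gamma*\beta^Z$.

\step{Step 3: Removing a direction.}
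The condition $\fb\mid z\fa^{-1}$ is periodic modulo $\Nm\fb$. Step 2 therefore gives a cell $\cC_2\subseteq\cC$ of modulus $\qp(R)$ with
\[\Big|\sum_{z\in\cC_2}D(z)\Big|\ge N^n/\qp(R).\]
Expand $D$ and fix $h_1$ by the pigeonhole principle. What remains is a box inner product in the directions $V_2,\ldots,V_s$, of size at least $1/\qp(R)$. The function at the zero vertex is $\one_{\cC_2}(z)(T\one_\cC)(z+h_1)$. The functions at the other vertices are tame, so their box norms are at most $\cL^{O(1)}$. By the Gowers--Cauchy--Schwarz inequality and translation invariance,
\[\|T\one_{\cC\cap(\cC_2+h_1)}\|_{V_2,\ldots,V_s}\ge1/\qp(R).\qedhere\]
\end{proof}

\section{Directional uniformity of the primes}\label{sec:primes}
In this section $K$ is any number field, $\Lambda$ is its von Mangoldt function on ideals, and $\kappa$ is the residue of $\zeta_K$ at $1$. Put $e_p=\prod_{\fp\mid p}(1-1/\Nm\fp)$.

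\subsection{The model}
We allow for a Siegel zero in the manner of Tao and Ter\"av\"ainen \cite{TT21}. For each ideal $\fq$, at most one Hecke character modulo $\fq$ has a real zero $1-\upsilon'>1-c_K/\log(4\Nm\fq)$. This character $\chi'$ is real and the zero is unique \cite[\S2.3]{Kai22}. We need the following theorem of Mitsui, in the form given by Kai.

\begin{theorem}[{\cite[\S3.1]{Kai22}}]\label{thm:mitsui}
Let $\fa$ be any nonzero fractional ideal and let $Y\ge2$. Let $\Omega\subseteq K\otimes\R$ be a convex open set on which $|\sigma x|\le Y(\Nm\fa)^{1/n}$ for all $\sigma$. Let $\Nm\fq\le e^{c\sqrt{\log Y}}$, and let $r\in\fa$ with $r\fa^{-1}$ coprime to $\fq$. Then
\[\sum_{\substack{z\in\Omega\cap(r+\fq\fa)\\ z\fa^{-1}\text{ prime}}}\log\Nm(z\fa^{-1})=\frac{\int_\Omega\big(1-\chi'(x,r)(|N_{K/\Q}x|/\Nm\fa)^{-\upsilon'}\big)\,dx}{\kappa\,|(\cO/\fq)^\times|\operatorname{covol}(\fa)}+O(Y^ne^{-c\sqrt{\log Y}}).\]
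Here $\chi'(x,r)$ is the common value of $\chi'(z\fa^{-1})$ over those $z\equiv r$ with the same real signs as $x$, and it is $0$ if $\chi'$ does not exist. The constants depend only on $K$.
\end{theorem}

Call a primitive real Hecke character \emph{exceptional} if its conductor has norm $q_*\le e^{\sqrt\cL}$ and it has a zero $1-\upsilon>1-c/\sqrt\cL$, where $c$ is a small constant. By considering the product of two conductors, we see that there is at most one exceptional character. If it exists, then $q_*\to\infty$ with $N$, since a fixed $L$-function has no zeros near $1$.

A pair of moderate numbers $R\le Q$ is \emph{admissible} if there is no exceptional character with $R<q_*\le Q$. Given such a pair, let $\chi$ be the exceptional character if it exists and $q_*\le R$. Otherwise put $\chi=0$, $\upsilon=0$, and $q_*=1$. Define
\[\nu=\frac{\rho_Q}{\kappa\prod_{p\le Q}e_p},\qquad\Lambda^\sharp_\fe(\fn)=\nu(\fn)\Big(1-\chi(\fn\fe)\big(\Nm\fn/\Nm\fe\big)^{-\upsilon}\Big),\qquad\Lambda^\sharp=\Lambda^\sharp_\cO.\]
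Mertens' theorem gives $\nu\ll\rho_Q\log Q$. If $\rho_Q(\fe)=1$ and $\fe\mid\fn$, then $\Lambda^\sharp(\fn/\fe)=\Lambda_\fe^\sharp(\fn)$. On a box, $\chi(z\fa^{-1})$ is periodic modulo $q_*$. So by \eqref{eq:rankin}, $(\Lambda^\sharp_\fe)_\fa$ is, up to a negligible function, a Type I sum of modulus $q_*$ whose level is an arbitrarily small power of $N$.

\begin{lemma}\label{lem:cells}
Let $(R,Q)$ be admissible and let $\cC$ be a cell at scale $X$ of modulus $q\le Q^{1/n}$. Let $\rho_Q(\fe)=1$ and $\Nm\fe\le X^{2n/3}$. Then
\[\sum_{z\in\cC\cap\fa\fe}\Lambda(z\fa^{-1}\fe^{-1})-\frac1{\Nm\fe}\sum_{z\in\cC}\Lambda_\fe^\sharp(z\fa^{-1})\]
is a negligible multiple of $X^n/\Nm\fe$.
\end{lemma}
\begin{proof}
Split $\cC$ into classes $r$ modulo $q'=qq_*$. If $r\fa^{-1}$ is not coprime to $q'$, both terms are negligible. So are the higher prime powers in the first term. Otherwise, the class meets $\fa\fe$ in a single class modulo $q'\fa\fe$, and we apply Theorem~\ref{thm:mitsui} to the ideal $\fa\fe$.

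If $\chi\ne0$, then $\chi'$ is induced by $\chi$. If $\chi=0$, admissibility shows that $\chi'$ is not induced by an exceptional character, since $q^n\le Q$. In that case $\upsilon'\gg1/\sqrt\cL$, and the term involving $\chi'$ is negligible.

For the second term, \eqref{eq:rankin} shows that $\nu$ has average $\kappa^{-1}\prod_{p\mid q'}e_p^{-1}$ on the class, with negligible error, in any box. The factor $\chi$ is constant on the class, and the remaining factor is smooth. The two main terms agree because $|(\cO/q'\cO)^\times|=q'^n\prod_{p\mid q'}e_p$.
\end{proof}

Vaughan's identity with both parameters equal to $X^{n/3}$ writes $\Lambda$ as a Type I sum of level $X^{2n/3}$ plus a Type II sum. So Proposition~\ref{prop:gowers} and Lemma~\ref{lem:cells} give the following.

\begin{corollary}\label{cor:Lambda}
Fix $t\ge2$. Let $(R,Q)$ be admissible, let $R'\ge R$ be moderate, and suppose that $Q$ exceeds a suitable $\qp(R')$. Then $\|(\Lambda-\Lambda^\sharp)_\fa\one_\Omega\|_{U^t}\le1/R'$ for every box $\Omega$ at any scale.
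\end{corollary}

\subsection{The middle range}
Let $n\ge2$. Lemma~\ref{lem:weight} provides a $1$-bounded $\lambda_0$, supported on $\Nm\fd\le N^{n/100}$, such that $\theta_0=\lambda_0*1$ is nonnegative, $\theta_0(\cO)=1$, and
\begin{equation}\label{eq:mean}
\sum_{\Nm\fe\le y}\theta_0(\fe)\ll y/\cL\quad\text{for }y\ge N^{n/3}.
\end{equation}
Put $\theta=\rho_Q\theta_0$. Then $\theta=\lambda*1$, where $\lambda=\mu_Q*(\rho_Q\lambda_0)$ is $1$-bounded.

Fix a Lipschitz function $W\colon[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $Y=N^{n(1/2-\eps)}$ and $w(\fe)=W(\Nm\fe/N^{n(1/2+\eps)})$. Split $\theta=\delta_1+\theta_{\rm sh}+\theta_{\rm mid}+\theta_{\rm lg}$, where
\[\theta_{\rm sh}=\theta\one_{1<\Nm\le Y},\qquad\theta_{\rm mid}=\theta w\one_{\Nm>Y},\qquad\theta_{\rm lg}=\theta(1-w).\]
Define the nonnegative functions
\[E=\theta_{\rm mid}*\Lambda,\qquad E^\sharp=\sum_\fe\frac{\theta_{\rm mid}(\fe)}{\Nm\fe}\Lambda_\fe^\sharp.\]
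By \eqref{eq:mean} and partial summation,
\begin{equation}\label{eq:small}
\sum_\fe\frac{\theta_{\rm mid}(\fe)}{\Nm\fe}\ll\eps,\qquad E^\sharp\ll\eps\nu
\end{equation}
for large $N$, with implied constants independent of $\eps$. When $n=1$ we put $E=E^\sharp=0$.

\begin{theorem}\label{thm:dir}
Fix $s\ge2$ and rational subspaces $V_1,\ldots,V_s\subseteq K$ of dimension $\max(1,n-1)$. There is $C\ge2$ such that the following holds. Let $(R,Q)$ be admissible with $Q=\exp((\log R)^C)$, and let $f$ be the restriction of $(\Lambda+E-\Lambda^\sharp-E^\sharp)_\fa$ to a box at scale $N$. Then $\|f\|_{V_1,\ldots,V_s}\le1/R$.
\end{theorem}
\begin{proof}
For $n=1$ this is Corollary~\ref{cor:Lambda}, so let $n\ge2$. All functions below are divisor-bounded uniformly in $Q$, so no implied constant depends on $C$.

\step{Step 1: Sums over cells.}
Apply Lemma~\ref{lem:cells} with $\fe=\cO$ and with each $\fe$ in the support of $\theta_{\rm mid}$. It shows that the sum of $f$ over any cell of modulus at most $Q^{1/n}$ is a negligible multiple of $N^n$.

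\step{Step 2: Decomposition.}
Since $\Lambda*\theta=\lambda*\log\Nm$, we have
\begin{equation}\label{eq:decomp}
\Lambda+E=\lambda*\log\Nm-\theta_{\rm sh}*\Lambda-\Lambda*\theta_{\rm lg}.
\end{equation}
Let $\lambda_1$ be the restriction of $\lambda$ to $\Nm\fd\le N^{n/50}$. By \eqref{eq:rankin}, we may replace $\lambda$ by $\lambda_1$ in the first and third terms at the cost of a negligible function. In the third term, the argument of $\Lambda$ has norm $O(Y)$. Write $\Lambda=\Lambda_1+\Lambda_2$ there, according to whether this norm is at most $N^{n/4}$ or not. Put
\[f_2=-\theta_{\rm sh}*(\Lambda-\Lambda^\sharp)-\Lambda_2*\big((1-w)\cdot((\lambda_1-\lambda_1^Q)*1)\big).\]
Up to a negligible function, $f-f_2$ is then a signed sum of
\[\lambda_1*\log\Nm,\quad\theta_{\rm sh}*\Lambda^\sharp,\quad\Lambda_1*\big((1-w)(\lambda_1*1)\big),\quad\Lambda_2*\big((1-w)(\lambda_1^Q*1)\big),\quad\Lambda^\sharp,\quad E^\sharp.\]

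Each of these is, up to a negligible function, a Type I sum of level $N^{n(1/2-\eps/2)}$ and modulus $q_*\le R$. For the second, we write
\[(\theta_{\rm sh}*\Lambda^\sharp)(\fn)=\sum_{\fb\mid\fn}\theta_{\rm sh}(\fb)\Lambda^\sharp_\fb(\fn)\]
and truncate $\mu_Q$ at $N^{n\eps/2}$. In the third and fourth, the factor $1-w$ is part of the weights $w_\fb$ of Definition~\ref{def:types}. Thus $f=f_1+f_2+f_3$, where $f_1$ is a Type I sum of this level and modulus and $f_3$ is negligible.

\step{Step 3: Choosing the parameters.}
By Proposition~\ref{prop:typeI}, there is $R_1=\qp(R)$, with $R_1\ge4R$, having the following property. If $\|f_1\|_{V_1,\ldots,V_s}\ge1/(2R)$, then $f_1$ has sum at least $N^n/R_1$, in absolute value, over some cell of modulus at most $R_1$.

In both terms of $f_2$, the short factor is supported on $Q<\Nm\fb\ll Y$. Let $R_2$ be a large power of $R_1$. If $C$ is large, Corollaries~\ref{cor:Lambda} and \ref{cor:trunc} show that the long factors have $U^t$ norm at most $1/R_2$. We may also assume that $Q\ge R_2^n$. We apply Proposition~\ref{prop:bilinear}, with $\eps/2$ in place of $\eps$, to indicators of cells and to the dual function of $f_2$. It gives
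\[\Big|\sum_{z\in\cC}f_2(z)\Big|\le N^n/R_1^2\quad\text{for every cell }\cC,\qquad\|f_2\|_{V_1,\ldots,V_s}\le1/R_1.\]
Together with Step 1, the first bound shows that all sums of $f_1$ over cells of modulus at most $R_1$ are smaller than $N^n/R_1$. Hence $\|f_1\|_{V_1,\ldots,V_s}<1/(2R)$, and the triangle inequality completes the proof.
\end{proof}

\section{Completing the proof}\label{sec:final}
We use the local densities and the sieve estimate from Appendix~\ref{app:sieve}. A subscript $j$ indicates an object attached to $K_j$, evaluated at the ideal $\psi_j(x)\fa_j^{-1}$. This ideal has norm $|P_j(x)|$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]\leavevmode

\step{Step 1: Reductions.}
There are $O(N^{n_j/2}\cL^{O(1)})$ ideals whose norm is at most $N^{1/2}$ or is a proper prime power of size $O(N^{n_j})$. Each arises from at most $N^{d-n_j}\cL^{O(1)}$ points $x$ with $|x|\ll N$. So all such $x$ may be ignored, and we may replace $\Lambda(|P_j|)$ by $\Lambda_j$. The theorem is then trivial if some $\fS_p$ vanishes, so assume that none does.

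Adding an unused variable if necessary, we assume that $d\ge2$. After a unimodular change of variables, no coordinate $x_i$ is proportional to a $\dot\psi_j$ with $n_j=1$. Then $\dot\psi_j(\{x_i=0\})$ has dimension at least $\max(1,n_j-1)$ for all $i$ and $j$.

Lemma~\ref{lem:sieve} shows that the sum over any dilated box $N\Omega'$ is $O(\vol(\Omega')N^d)+o(N^d)$. By Jordan measurability, we may therefore assume that $\Omega$ is a small box on whose closure no $N_{K_j/\Q}\circ\dot\psi_j$ vanishes. Then $\psi_j(N\Omega)$ lies in a box at scale $N$ for each $j$.

\step{Step 2: Choosing the models.}
Fix $\eps$ and put $Q_0=\cL$. For $j=1,\ldots,k$ in turn, we choose an admissible pair $(R_j,Q_j)$ for $K_j$ as in Theorem~\ref{thm:dir}, with
\[R_j\ge\exp((\log Q_{j-1})^5).\]
The subspaces to which that theorem is applied are specified in Step 4. Such a pair exists: of two consecutive intervals of the form $(R,\exp((\log R)^C)]$, at most one contains the norm of the exceptional conductor. Define
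\[S_j=\sum_{x\in N\Omega}\prod_{i\le j}\Lambda_i^\sharp\prod_{i>j}\Lambda_i.\]
We wish to evaluate $S_0$. With $f_j=\Lambda_j+E_j-\Lambda_j^\sharp-E_j^\sharp$, we have
\begin{equation}\label{eq:telescope}
S_{j-1}-S_j=\sum_{x\in N\Omega}(f_j-E_j+E_j^\sharp)\prod_{i<j}\Lambda_i^\sharp\prod_{i>j}\Lambda_i.
\end{equation}

\step{Step 3: The middle range.}
We claim that $E_j$ and $E_j^\sharp$ contribute $O(\eps N^d)$ to \eqref{eq:telescope}, with a constant independent of $\eps$. For $E_j^\sharp$, this follows from \eqref{eq:small} and Lemma~\ref{lem:sieve}, with $y_i=Q_i$ for $i\le j$ and $y_i=N^{\eta_0}$ for $i>j$.

For $E_j$, fix $\fe$ in the support of $\theta_{\rm mid}$. The norm of $\fe$ has no prime factor below $Q_j$, so it is coprime to the index of $\dot\psi_j(\Z^d)$ in $\fa_j$. Hence the $x$ with $\psi_j(x)\in\fa_j\fe$ form a coset of a lattice of index $\Nm\fe$. This lattice has a basis of vectors of length $O(N^{1/2+\eps})$.

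As in Step 1, we may assume that $\psi_j(x)\fa_j^{-1}\fe^{-1}$ has prime norm. Then $P_j(x)$ has no prime factor $p\le N^{\eta_0}$ apart from those dividing $\Nm\fe$. Apply Lemma~\ref{lem:sieve} with $y_i=Q_i$ for $i<j$ and $y_i=N^{\eta_0}$ for $i\ge j$. There are $O(\cL)$ primes dividing $\Nm\fe$ and all exceed $\cL$, so omitting them from the sieve costs a factor $O(1)$. Thus $\fe$ contributes $O(\theta_{\rm mid}(\fe)N^d/\Nm\fe)$, and \eqref{eq:small} proves the claim.

\step{Step 4: The uniform part.}
We claim that $f_j$ contributes $o(N^d)$ to \eqref{eq:telescope}. For $i<j$, truncate $\mu_{Q_i}$ at $Q_i^{(\log\cL)^2}$ in the definition of $\Lambda_i^\sharp$. Also freeze its smooth factor on boxes of side $Ne^{-(\log\cL)^2}$. By \eqref{eq:rankin} and interpolation, the resulting error is smaller than any power of $\cL$ in each fixed $L^p$ norm. All the other factors are tame, so H\"older's inequality lets us ignore this error.

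The product $\prod_{i<j}\Lambda_i^\sharp$ has now become a linear combination of indicators of sets $\mathcal X=\mathcal X_1\times\cdots\times\mathcal X_d\subseteq N\Omega$, where the $\mathcal X_i$ are arithmetic progressions. The absolute values of the coefficients sum to at most $\exp(k(\log Q_{j-1})^4)$. By the choice of $R_j$, it suffices to prove that
\begin{equation}\label{eq:gvn}
\sum_xf_j(x)\prod_{i>j}\Lambda_i(x)\prod_{i=1}^d\one_{\mathcal X_i}(x_i)\ll N^d\cL^k/R_j.
\end{equation}

Regard $x$ as an element of $(\Z/M\Z)^d$ for a large prime $M\asymp N$. Each factor other than $f_j$ is $O(\cL)$. Each is also invariant under the reduction of a subspace, namely $\ker\dot\psi_i$ or $\{x_i=0\}$. By transversality and Step 1, this subspace contains a subspace $U$ which $\dot\psi_j$ maps onto a subspace $V\subseteq K_j$ of dimension $\max(1,n_j-1)$. We translate $x$ by independent uniform elements of the reductions of these $U$ and apply \eqref{eq:boxCS}. This bounds the left side of \eqref{eq:gvn} by $O(N^d\cL^k)$ times the box norm of $f_j$ along the corresponding subspaces $V$. Theorem~\ref{thm:dir} gives \eqref{eq:gvn}.

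\step{Step 5: The main term.}
It remains to evaluate $S_k$. Lemma~\ref{lem:sieve} with $y_j=Q_j$, together with \eqref{eq:local} and \eqref{eq:series}, gives
\[\sum_{x\in N\Omega}\prod_j\nu_j=\Big(\vol(\Omega)\prod_p\fS_p+o(1)\Big)N^d.\]
The other terms in $S_k$ carry an additional factor $\pm\prod_{j\in J}\chi_j|P_j|^{-\upsilon_j}$, where $J$ is a nonempty set of indices with $\chi_j\ne0$. On $N\Omega$ we have $|P_j|^{-\upsilon_j}=N^{-n_j\upsilon_j}(1+o(1))$. So it suffices to show that $\sum_x\prod_j\nu_j\prod_{j\in J}\chi_j=o(N^d)$.

Let $q$ be the product of the norms of the conductors of the $\chi_j$ with $j\in J$. Apply Lemma~\ref{lem:sieve} in each class modulo $q$, and then the Chinese remainder theorem. Up to $o(N^d)$, we obtain the same main term as above, except that each local density $\pi_p$ with $p\mid q$ is replaced by a twisted density. The twisted density is at most $\pi_p$ in absolute value.

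Let $p$ be the largest prime factor of $q$. The conductor of a quadratic character is squarefree apart from a bounded factor, so $p\to\infty$ with $N$. At a ramified prime $\fp\mid p$, the local component of $\chi_j$ is the Legendre symbol of the norm from $\cO/\fp$ to $\mathbb F_p$. Hence the twisted density at $p$ is
\[\pm\E_{x\in\mathbb F_p^d}\Big(\frac{G(x)}p\Big)+O(1/p),\]
where $G$ is a nonconstant divisor of $P_1\cdots P_k$ modulo $p$. For large $p$, this product splits into pairwise non-proportional affine-linear factors over $\overline{\mathbb F}_p$. So in a suitable direction, $G$ is nonconstant and squarefree on all but a proportion $O(1/p)$ of lines. Weil's bound shows that the twisted density is $O(p^{-1/2})$, whereas $\pi_p\gg1$. These terms are therefore $o(N^d)$.

We have shown that $\limsup_{N\to\infty}|S_0/N^d-\vol(\Omega)\prod_p\fS_p|\ll\eps$, with an implied constant independent of $\eps$. Letting $\eps\to0$ proves the theorem.
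\end{proof}

\appendix
\section{On concatenation}\label{app:concat}
\begin{proof}[Proof of Lemma~\ref{lem:concat}]
The quantity $[f]_{\mu_1,\ldots,\mu_s}$ is nonnegative and symmetric in the measures. Moreover $[f]_{\vec\mu,\vec\mu'}$ is an average of the quantities $[f']_{\vec\mu}$, where $f'$ runs over the multiplicative derivatives of $f$ along $\vec\mu'$. We write $G$ for the uniform measure.

\step{Step 1: Doubling the first measure.}
We claim that
\begin{equation}\label{eq:double}
\big(\E_i[f]_{\mu_{1,i},\ldots,\mu_{s,i}}\big)^{2^{2s-1}}\le\E_{i,i'}[f]_{\mu_{1,i}*\mu_{1,i'},\,\mu_{2,i},\ldots,\mu_{s,i},\,\mu_{2,i'},\ldots,\mu_{s,i'}}.
\end{equation}
Write $[f]_{\mu_{1,i},\ldots,\mu_{s,i}}=\E_xf(x)D_i(x)$, where
\[D_i(x)=\E_{h_j,h_j'\sim\mu_{j,i}}\prod_{\omega\ne0}f(x+\omega\cdot(h'-h)).\]
By Cauchy--Schwarz, the square of $\E_i\E_xfD_i$ is at most $\E_{i,i'}\E_xD_iD_{i'}$. Use variables $k_j,k_j'$ in $D_{i'}$, and translate $x$ by $\Sigma=\sum_{j\ge2}(h_j+k_j)$. A factor of $D_i$ with $\omega_j=1$ for some $j\ge2$ no longer depends on $h_j$. Likewise for $D_{i'}$ and $k_j$. The only other factors are
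\[f(x+\Sigma+h_1'-h_1)f(x+\Sigma+k_1'-k_1).\]
Apply \eqref{eq:boxCS} in the $2s-2$ variables $h_j,k_j$ with $j\ge2$, and translate $x$ by $h_1+k_1$. The shifts $h_1'+k_1$ and $h_1+k_1'$ are independent, and each has law $\mu_{1,i}*\mu_{1,i'}$. This gives \eqref{eq:double}.

\step{Step 2: Making the first measure uniform.}
Applying \eqref{eq:double} $\log_2m$ times gives
\[\E_{i_1,\ldots,i_m}[f]_{\pi,\,(\mu_{j,i_u})_{j\ge2,\,u\le m}}\ge\delta^{O(1)},\qquad\pi=\mu_{1,i_1}*\cdots*\mu_{1,i_m}.\]
By \eqref{eq:flat} and Markov's inequality, we may restrict to tuples with $\sum_\xi|\widehat\pi(\xi)|^2\le T$, where $T=\delta^{-O(1)}$. For such $\pi$ and any real $g$,
\[[g]_\pi=\sum_\xi|\widehat\pi(\xi)|^2|\widehat g(\xi)|^2\le T^{1/2}[g]_{G,G}^{1/2}.\]
Taking $g$ to be a derivative of $f$ and applying Cauchy--Schwarz, we obtain
\[\E_{i_1,\ldots,i_m}[f]_{G,G,\,(\mu_{j,i_u})_{j\ge2,\,u\le m}}\ge\delta^{O(1)}.\]

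\step{Step 3: Induction.}
If $s=1$ we are done. Otherwise take $u=1,\ldots,m$ in turn. Fix the indices other than $i_u$, and take derivatives along all measures which do not depend on $i_u$. A proportion $\delta^{O(1)}$ of the resulting functions $f'$ satisfy $\E_{i_u}[f']_{\mu_{2,i_u},\ldots,\mu_{s,i_u}}\ge\delta^{O(1)}$. By the case $s-1$ of the lemma, these $f'$ have a Gowers norm at least $\delta^{O(1)}$. So we may replace the measures depending on $i_u$ by $O(1)$ copies of $G$. After $m$ rounds only copies of $G$ remain.
\end{proof}

\section{Deferred sieve estimates}\label{app:sieve}
We use the fundamental lemma of the sieve \cite[Lemma~6.3]{IK04} in the following form. For $\Delta_0\ge y\ge2$ there are $1$-bounded weights $\lambda_m^\pm$, supported on the squarefree $m\le\Delta_0$ composed of primes $p\le y$, with $\lambda_1^\pm=1$. The sums $\sum_{m\mid l}\lambda_m^\pm$ bound from above and below the indicator that $l$ has no prime factor $p\le y$. If $g$ is multiplicative, $0\le g(p)<1$, and $g(p)\ll1/p$, then
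\[\sum_m\lambda_m^\pm g(m)=(1+O(e^{-u}))\prod_{p\le y}(1-g(p)),\]
provided that $u=\log\Delta_0/\log y$ exceeds a constant. We fix a sufficiently small $\eta_0>0$, depending only on the norm system.

\begin{lemma}\label{lem:weight}
There is a $1$-bounded $\lambda_0$, supported on $\Nm\fd\le N^{n/100}$, such that $\theta_0=\lambda_0*1$ is nonnegative, $\theta_0(\cO)=1$, and \eqref{eq:mean} holds.
\end{lemma}
\begin{proof}
Take $\Delta_0=N^{1/100}$ and sift by the primes up to $N^{\eta_0}$. Put $\theta_0(\fn)=\sum_{m\mid\Nm\fn}\lambda_m^+$. By inclusion--exclusion $\theta_0=\lambda_0*1$, where $\lambda_0(\fd)=\mu(\fd)\mu(m)\lambda_m^+$ and $m$ is the radical of $\Nm\fd$. The number of ideals of norm at most $y$ is $\kappa y+O(y^{1-1/n})$. So the sum in \eqref{eq:mean} is
\[\kappa y\sum_m\lambda_m^+\prod_{p\mid m}(1-e_p)+O(y^{1-1/n}N^{1/100})\ll y\prod_{p\le N^{\eta_0}}e_p+yN^{-1/4}\ll y/\cL.\qedhere\]
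\end{proof}

Now consider a transverse system with every $\fS_p>0$. The conjugates of $\psi_j$ have linearly independent linear parts and are permuted transitively by the Galois group. Hence $P_j$ is irreducible. The $P_j$ are pairwise non-proportional, because the kernels of the $\dot\psi_j$ are distinct.

For large $p$, the map $\psi_j$ is onto $\fa_j/p\fa_j$, so $\mathbb P[p\nmid P_j]=e_{j,p}$. Two distinct $P_j$ vanish together modulo $p$ with probability $O(p^{-2})$. Thus for each $J\subseteq\{1,\ldots,k\}$,
\begin{equation}\label{eq:local}
\mathbb P[p\nmid P_j\text{ for all }j\in J]=(1+O(p^{-2}))\prod_{j\in J}e_{j,p}.
\end{equation}
By Mertens' theorem for $K_j$, we have $\prod_{p\le y}e_{j,p}/(1-1/p)\to1/\kappa_j$. Therefore
\begin{equation}\label{eq:series}
\prod_p\fS_p=\prod_j\kappa_j^{-1}\prod_p\frac{\mathbb P[p\nmid P_1\cdots P_k]}{e_{1,p}\cdots e_{k,p}},
\end{equation}
and the last product converges absolutely.

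\begin{lemma}\label{lem:sieve}
Let $\mathcal B\subseteq\R^d$ be a box with sides $O(N)$. Let $L\subseteq\Z^d$ be a lattice of index $\Delta$ with a basis of vectors of length at most $N^{3/4}$. Let $2\le y_1,\ldots,y_k\le N^{\eta_0}$, and put
\[u=\cL/(20\log\max_jy_j),\qquad\pi_p=\mathbb P[p\nmid P_j\text{ for all }j\text{ with }y_j\ge p].\]
Consider the points $x\in\mathcal B$, in a given coset of $L$, such that $p\nmid P_j(x)$ whenever $p\le y_j$ and $p\nmid\Delta$. Their number is
\[(1+O(e^{-u}))\frac{\vol(\mathcal B)}\Delta\prod_{p\nmid\Delta}\pi_p+O(N^{d-1/10}/\Delta).\]
Moreover $\prod_p\pi_p\ll\prod_j1/\log y_j$.
\end{lemma}
\begin{proof}
Let $m\le N^{1/20}$ be coprime to $\Delta$. The number of points of the coset which lie in $\mathcal B$ and in a given class modulo $m$ is
\[\frac{\vol(\mathcal B)+O(mN^{d-1/4})}{\Delta m^d}.\]
Sum over the relevant classes, of which there are at most $m^d$. Then apply the fundamental lemma with $\Delta_0=N^{1/20}$, taking $g(p)=1-\pi_p$ for $p\nmid\Delta$ and $g(p)=0$ otherwise. The remainders total $O(N^{d-1/4+1/10}/\Delta)$. The last assertion follows from \eqref{eq:local} and Mertens' theorem.
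\end{proof}

\end{document}
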